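\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\newcommand{\Lo}{\mathcal L_o}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\res}{res}
\newcommand{\gen}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newenvironment{claimproof}
{\begin{trivlist}\item\textit{Proof of Claim.}~}{\hfill$\Box$ (Claim)\end{trivlist}}

\begin{document}

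\title{Imaginaries in $T$-convex Valued Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the imaginaries of an o-minimal field with a $T$-convex valuation ring, for every o-minimal theory $T$, power-bounded or not. Over any base model, each imaginary has a unique prime resolution, and is determined by a definable module of tangent vectors attached to that resolution. Consequently, once an element outside the valuation ring is named, the theory eliminates imaginaries in sorts whose elements are orbits of finitely many o-minimal vector fields, each followed at finite or at infinitesimal speed. For power-bounded $T$, domination of imaginaries by the value group and residue field reduces to the field sort.
\end{abstract}
\maketitle

\section{Introduction}

Haskell, Hrushovski and Macpherson \cite{HHM1} showed that the imaginaries of an algebraically closed valued field are coded in the geometric sorts, that is, by lattices and their reductions. Mellor \cite{M} proved the same for real closed valued fields, and there are now classifications for large classes of pure henselian fields \cite{HR,RV}. Additional structure changes the picture, since restricted exponentiation already produces imaginaries which are not geometric \cite{HHM3}. In their work on residue field domination, Ealy, Haskell and Ma\v{r}\'{i}kov\'{a} \cite{EHM} raise the problem of finding the sorts needed for an o-minimal field with a $T$-convex valuation. Following \cite[Chapter 11]{HHM2}, they construct prime resolutions of the geometric imaginaries when $T$ is power-bounded. Later work on structures interpretable in these fields, such as \cite{HHP}, has had to proceed without a description of the imaginaries.

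The purpose of this paper is to give such a description, with no hypothesis on $T$. It applies in particular to $\mathbb R_{\mathrm{an},\exp}$ and to Pfaffian closures, for which the value group is not o-minimal and there are no maximal models. The main results are as follows; the terms are explained below.

\begin{enumerate}[1)]
\item Over any model, every imaginary has a unique prime resolution. It is atomic and minimal, and adds no residues (Theorem~\ref{resolution}).
\item The resolution carries a canonical definable module over the valuation ring, the tangent module (Theorem~\ref{tangent}), and the imaginary is the code of a leaf of this module (Theorem~\ref{main}).
\item With one constant, every $T$-convex theory eliminates imaginaries in the leaf sorts (Corollary~\ref{EI}).
\item The resolution and the tangent module are complete invariants of an imaginary, up to interdefinability and conjugacy (Theorem~\ref{galois} and Corollary~\ref{invariants}).
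\end{enumerate}
Thus an arbitrary definable equivalence relation can be replaced by linear infinitesimal data, and 4) says exactly when two sets of data give the same imaginary. The leaves are analogues of the orbits of control theory \cite{S}, and 4) resembles Jacobson's correspondence between subfields and spaces of derivations. Which systems of vector fields have definable leaves depends on $T$, and we do not determine this. Nor do we treat domination in the field sort.

Let $T$ be a complete o-minimal theory extending that of real closed fields, in a language $\Lo$. We use standard o-minimal calculus and cell decomposition \cite{vdD} freely. A convex subring of a model of $T$ is {\em $T$-convex} if it is closed under all continuous $\emptyset$-definable functions of one variable. We work in a monster model $\R$ of $T$ expanded by a proper $T$-convex subring $\V$, with maximal ideal $\m$, residue map $\res\colon\V\to k$ and value group $\Gamma$. The word {\em definable} refers to this expansion and allows parameters, and $\dcl$ is taken in $\R^{\mathrm{eq}}$. A {\em model} is a small elementary substructure of $\R$. We write $k_M$ and $\Gamma_M$ for the residue field and value group of a model $M$, and $M\gen a$ for the $\Lo$-definable closure of $Ma$. Rank and independence of tuples from $\R$ are those of $T$.

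We fix a model $C$, and all models are assumed to contain it. One may take $C=\gen c$ for a single constant $c>\V$. A {\em term} is a function which is $\Lo$-definable over $C$. The letter $I$, with or without subscripts, always denotes either $\V$ or $\m$.

\begin{definition}\label{leaf}
Let $U\subseteq\R^n$ be $C$-definable, and let $(\Lambda(x))_{x\in U}$ be a $C$-definable family of $\V$-submodules of $\R^n$. A {\em path} is a continuous $\Lo$-definable map $\gamma\colon[0,1]\to\R^n$. A path in $U$ is {\em horizontal} if $\gamma'(\tau)\in\Lambda(\gamma(\tau))$ for all but finitely many $\tau$. Being joined by a horizontal path is an equivalence relation on $U$, whose classes are the {\em leaves}. If this relation is definable and
\[
\Lambda(x)=I_1\xi_1(x)\oplus\dots\oplus I_p\xi_p(x),
\]
where the vector fields $\xi_j$ are given by terms and are $C^1$ and linearly independent on an open set containing $U$, then the set of leaves is a {\em leaf sort}.
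\end{definition}

\begin{example}
The leaves of $\m\,\partial_x$ on $\V$ form $k$, and those of $\V\,x\partial_x$ on $\R^{>0}$ form $\Gamma$. The sort of lattices in $\R^n$ is obtained in the same way from the left-invariant vector fields on the group of upper triangular matrices with positive diagonal. If $T$ defines restricted exponentiation, the leaves of $\m\,(\partial_x+y\partial_y)$ are the sets $\{(x+s,y\exp s):s\in\m\}$; compare \cite{HHM3}.
\end{example}

The following results on $T$-convexity are all that we need. In them, $M$ is a model.

\begin{fact}\label{QE}\cite[3.10, 3.14]{vdDL}
Every $M$-definable subset of $\R^n$ is a boolean combination of $\Lo$-definable sets and sets $\{x:h(x)\in\V\}$ with $h$ an $\Lo$-definable function, all over $M$. Every definable subset of $\R$ is a finite union of convex sets.
\end{fact}

\noindent In particular $M\gen a$ is a model for every tuple $a$. So every nonempty set definable over $Ma$ contains a point $g(a)$ with $g$ an $\Lo$-definable map over $M$. We use this constantly.

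\begin{fact}\label{two}\cite[3.6, 3.7]{vdDL}
The $T$-convex subrings of a simple $\Lo$-elementary extension $M\gen t$ which lie over $\V\cap M$ are the convex hull of $\V\cap M$ and the ring $\{y:|y|<M^{>\V}\}$, which may coincide. Hence an $\Lo$-type over $M$ in $n$ variables has at most $2^n$ completions.
\end{fact}

\begin{fact}\label{residue}\cite[Theorems A and B]{vdD2}
The residue field is naturally a model of $T$, and every $M$-definable subset of $k^n$ is $\Lo$-definable over $k_M$. If $T$ is power-bounded, the structure induced on $\Gamma$ is o-minimal.
\end{fact}

\begin{definition}
An element $b$ is {\em large in $I$ over $M$} if $b\in I$ and $b>I\cap M$. A tuple $b\in I_1\times\dots\times I_r$ is {\em large over $M$} if each $b_j$ is large in $I_j$ over $M\gen{b_1,\dots,b_{j-1}}$.

An {\em end chart} for a convex set $Y\subseteq\R$ is an $\Lo$-definable $C^1$ function $f$ with $f'>0$ on an interval $[\theta,\theta']$, where $0<\theta\in I<\theta'$, which maps $I^{\ge\theta}$ onto a final segment of $Y$.
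\end{definition}

\noindent By Fact~\ref{QE}, for given $I_1,\dots,I_r$ all large tuples have the same type over $M$. A formula over $M$ holds of the large elements of $I$ if and only if it holds on a final segment of $I$.

\begin{lemma}\label{basic}
Let $M$ be a model, and let $u\in\V$ with $\res u\notin k_M$.
\begin{enumerate}[i)]
\item If $J\subseteq\V$ is an interval with $\res(J)\cap k_M=\emptyset$, then all points of $J$ have the same type over $M$. There is such an interval $[u-\eta,u+\eta]$ with $\eta>\m$.
\item Let $g$ be $\Lo$-definable over $M$, and $B$ an $M$-definable $\V$-submodule of $\R$. If $g(u)\in M+B$, then $g'(u)\in B$.
\item We have $k_{M\gen u}=k_M\gen{\res u}$. If $s$ is large in $\m$ over $M$, then $k_{M\gen s}=k_M$. If $b$ is a large tuple over $M\gen u$, then $\res u\notin k_{M\gen b}$.
\item Let $Y$ be a nonempty $M$-definable convex set which is bounded above and has no supremum. Then $Y$ has an end chart over $M$, and every nonempty $\Lo$-definable subset of $Y$ has its supremum in $Y$.
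\end{enumerate}
\end{lemma}

\begin{proof}
i) If an $M$-definable initial segment of $\V$ separated two points of $J$, the supremum of its image in $k$ would lie in $\res(J)\cap k_M$. The second statement holds by saturation.

ii) On the interval $J$ given by i), $g$ is $C^1$ with values in one coset of $B$. By the mean value theorem $g'\in B$ at some point of $J$, hence at $u$.

iii) If $g(u)\in\V$, then $g'\in\V$ on $J$, so $\res g$ is constant on $u+\m$. Thus $\res g(u)$ is definable from $M$ and $\res u$, and Fact~\ref{residue} gives the first statement (which is \cite[5.1]{vdDL}). For the second, let $t$ be large in $\V$ over $M$. By Fact~\ref{two}, $M\gen{1/s}$ is isomorphic to $M\gen t$ equipped with the convex hull of $\V\cap M$. If $z$ is in this convex hull, then $\res z\in k_M\gen{\res t}$ is the germ at infinity of a bounded function definable in $k_M$. If the limit of that function is $\res z_0$, with $z_0\in M$, then $z-z_0$ is in the maximal ideal of the convex hull. The third statement follows from the first two, one coordinate at a time, by exchange in $k$.

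iv) By Fact~\ref{QE}, some condition $h(y)\in\V$ over $M$ changes its truth value at the upper end of $Y$. On an interval around this cut, $h$ is $C^1$ with $h'\ne0$. One of $|h|$ and $1/|h|$ is increasing there, and its inverse is an end chart. If the supremum of a subset of $Y$ were not in $Y$, it would be the supremum of $Y$.
\end{proof}

\section{Prime resolutions}

We first show that every imaginary is the code of a set on which the automorphisms fixing it act transitively. For geometric imaginaries and power-bounded $T$, the existence of prime resolutions is \cite[Theorem~4.5]{EHM}. The proof below is different and needs no information about the sorts.

\begin{definition}
A tuple $a\in\R^n$ {\em resolves} the imaginary $e$ if $a$ is independent over $C$, $e\in\dcl(Ca)$, and $\tp(a/Ce)$ is isolated.
\end{definition}

\begin{theorem}\label{resolution}
Let $e$ be an imaginary. Every tuple $a$ from $\R$ of minimal length with $e\in\dcl(Ca)$ resolves $e$. If $a$ resolves $e$, then $D=C\gen a$ is atomic, prime and minimal over $Ce$, and is unique up to isomorphism over $Ce$. Furthermore $k_D=k\cap\dcl(Ce)$, and if $T$ is power-bounded then $\Gamma_D=\Gamma\cap\dcl(Ce)$.
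\end{theorem}

\begin{proof}
Let $a\in\R^n$ have minimal length, write $e=F(a)$ with $F$ definable over $C$, and let $X_0=F^{-1}(e)$. By minimality, every point of $X_0$ is independent over $C$. So $X_0$ misses the boundary of every subset of $\R^n$ which is $\Lo$-definable over $C$. Hence each definably connected $\Lo$-definable subset of $X_0$ lies in a single $\Lo$-type over $C$.

By Fact~\ref{QE}, $X_0$ is a finite union of sets
\[
Z=\{x\in S: h_i(x)\in\V,\ g_j(x)\notin\V\text{ for all }i,j\},
\]
with $S$ and the finitely many $h_i,g_j$ all $\Lo$-definable. Such a set is the directed union of the sets $\{x\in S:|h_i(x)|\le t,\ |g_j(x)|\ge t'\text{ for all }i,j\}$, for $t\in\V$ and $t'>\V$. These lie in one $\Lo$-definable family, so there is a bound on their numbers of definably connected components. The same bound applies to the number of $\Lo$-types over $C$ realized in $Z$. By Fact~\ref{two}, only finitely many complete types over $C$ are realized in $X_0$. For $x\in X_0$, the type $\tp(x/C)$ determines $\tp(x/Ce)$, since $F(x)=e$. So the $Ce$-definable set $X_0$ meets finitely many types over $Ce$, and they are all isolated.

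Now suppose $a$ resolves $e$. Then $D$ is atomic over $Ce$. Every model $M$ with $e\in\dcl(M)$ realizes $\tp(a/Ce)$, so $D$ embeds in $M$ over $Ce$. If $M\subseteq D$, then $M=D$ by comparing ranks over $C$. Thus $D$ is prime and minimal, and therefore unique.

An element of $k_D$ has isolated type over $Ce$. As $k$ is o-minimal, the set of realizations is a point or an open interval with endpoints in $\dcl(Ce)\cup\{\pm\infty\}$. Such an interval contains a point of $\dcl(Ce)$, so the set is a point. The same argument applies to $\Gamma$ when $T$ is power-bounded, because $\Gamma_C\ne0$. The reverse inclusions hold as $D$ is a model.
\end{proof}

Write $\mathcal S(A)=(k\cup\Gamma)\cap\dcl(CA)$. As in \cite[Definition~1.7]{EHM}, $\tp(A/C)$ is {\em dominated by the value group and residue field} if $\tp(A/C\mathcal S(B))\vdash\tp(A/CB)$ whenever $\mathcal S(A)$ and $\mathcal S(B)$ are independent over $\mathcal S(C)$.

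\begin{corollary}
Let $T$ be power-bounded. If the type over $C$ of every finite tuple from $\R$ is dominated by the value group and residue field, then so is the type of every imaginary.
\end{corollary}

\begin{proof}
Let $a$ resolve $e$, so that $\mathcal S(a)=\mathcal S(e)$, and let $\mathcal S(B)$ be independent from this set. If an automorphism over $C\mathcal S(B)$ maps $ae$ to $a'e'$, then $a\equiv_{CB}a'$, and so $e\equiv_{CB}e'$.
\end{proof}

Call a subset of $\R$ an {\em atom} over $e$ if it is the set of realizations of an isolated type over $Ce$. We need to know where an atom can end. This is where the constant $c$ is essential to our argument, since $\m^{>0}$ is a complete type over $\emptyset$.

\begin{lemma}\label{atoms}
An infinite atom $Z$ is convex and bounded, and has no supremum. If $Z\subseteq\m$, then $Z$ has an upper bound in $\m$.
\end{lemma}

\begin{proof}
We begin with a remark about subrings.

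\begin{claim}
The only definable proper $T$-convex subring of $\R$ is $\V$.
\end{claim}

\begin{claimproof}
Suppose $W$ is another, definable over $M$, and let $W_1\subsetneq W_2$ be the rings $\V\cap M$ and $W\cap M$ in the appropriate order. As $W$ has an end chart, the cuts of $M$ just above $W_1$ and $W_2$ are realized in the same simple extension, say by $t$ and $z$. Give $M\gen z$ the $T$-convex ring over $W_2$ which contains $z$. By Lemma~\ref{basic}~iii) for $(M,W_2)$, its residue field consists of germs at infinity over the residue field of $W_2$. The residue of $t$ is a bounded germ, so it has a limit, and hence $|t-t_0|<1$ for some $t_0\in W_2$. But the cut above $W_1$ cannot lie between $t_0-1$ and $t_0+1$.
\end{claimproof}

The convex components of $Z$ are $Ce$-definable, so $Z$ is convex. Also $Z\cap C=\emptyset$. Fix $c\in C$ with $c>\V$. Let $h$ range over the increasing bijections of $\R$ which are $\Lo$-definable over $\emptyset$. Each of these preserves $\V$. For each continuous $g$ which is $\Lo$-definable over $\emptyset$, there is such an $h$ with $|g(x)|\le h(|x|)$. So a cut above $\V$ which is preserved by every $h$ is the upper end of a $T$-convex subring.

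If $Z$ is unbounded above, then so is the atom $h(Z)$, and hence $h(Z)=Z$. The lower end of $Z$ lies above $c$, and this contradicts the claim. The same applies to $-Z$. If $Z$ had a supremum $r$, then $r\in\dcl(Ce)$ and $1/(r-Z)$ would be an unbounded atom. Finally, if $Z$ is a final segment of $\m$, then $1/Z$ is an initial segment of $\R^{>\V}$ bounded by $c$. It is preserved by every $h$, and its upper end contradicts the claim.
\end{proof}

\section{The tangent module}

From now on $a\in\R^n$ resolves $e=F(a)$, where $F$ is $C$-definable. We write $D=C\gen a$, and $X$ for the set of realizations of $\tp(a/Ce)$. The code of $X$ is interdefinable with $e$ over $C$. Note that $a$ also resolves $(e,a_j)$ for each $j$, the corresponding set being the fiber $\{x\in X:x_j=a_j\}$. This allows induction on the number of coordinates of $a$ outside $\dcl(Ce)$.

\begin{definition}
A {\em generic arc} in a $Ce$-definable set $Z$ is a triple $(M,g,u)$, where $M$ is a model with $e\in\dcl(M)$, $g$ is $\Lo$-definable over $M$, $u\in\V$, $\res u\notin k_M$ and $g(u)\in Z$. We call $g'(u)$ a {\em generic velocity} of $Z$ at $g(u)$. A $D$-definable $\V$-submodule $\Lambda$ of $\R^n$ is {\em admissible} if it contains every generic velocity of $X$ at $a$.
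\end{definition}

Given an admissible $\Lambda$, we write $\Lambda(x)$ for the set obtained by putting $x$ for $a$ in a formula which defines $\Lambda$ over $Ca$. For $x\in X$, it contains the generic velocities at $x$. A module which is admissible for $e$ is also admissible for $(e,a_j)$.

Suppose $a_j\notin\dcl(Ce)$. Then $Y=\{x_j:x\in X\}$ is an infinite atom. By Lemmas~\ref{atoms} and~\ref{basic}~iv) there are terms $f,\theta$ such that $f(a,\cdot)$ is an end chart for $Y$ on $I^{\ge\theta(a)}$. The same then holds with any $x\in X$ in place of $a$.

\begin{lemma}\label{ends}
With this notation, the following hold.
\begin{enumerate}[i)]
\item An element which is large in $I$ over $C\gen x$ for one $x\in X$ is so for all $x\in X$. We call it simply {\em large}.
\item If $t$ is large, there is $x\in X\cap D\gen t^n$ with $f(x,t)=a_j$.
\item If $x\in X$ and $\kappa$ is large, there is a generic arc $(M,g,u)$ in $Y$ of the form $g(z)=f(x,\lambda z)$ with $\lambda u=\kappa$. Its velocity is a unit of $\V$ times $\kappa\,\partial_tf(x,\kappa)$.
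\end{enumerate}
\end{lemma}

\begin{proof}
i) For $I=\V$, this holds because all the $C\gen x$ have the same residue field. An element of $\m\cap C\gen x$ lies in an atom contained in $\m$. By Lemma~\ref{atoms} this atom has an upper bound in $\m$, hence one in $\m\cap C\gen{x'}$ for any $x'\in X$.

ii) Some automorphism over $Ce$ maps $f(a,t)$ to $a_j$. By i) it maps $t$ to a large element. So the formula $(\exists x\in X)\,f(x,t)=a_j$ holds for one large element, and hence for all. A witness can be found in the model $D\gen t$.

iii) If $I=\V$, take $\lambda=1$ and $M=C\gen x$. If $I=\m$, take any positive $u\in\V$ with $\res u\notin k_D$. Then $\lambda=\kappa/u$ is large, since $\kappa>\sqrt\delta>u\delta$ for all positive $\delta\in\m\cap D$. So $M=C\gen{x,\lambda}$ has residue field $k_D$, by Lemma~\ref{basic}~iii).
\end{proof}

\begin{proposition}\label{connected}
If $\Lambda$ is admissible, any two points of $X$ are joined by a path in $X$ which is horizontal for $\Lambda$.
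\end{proposition}

\begin{proof}
If $X$ is a point there is nothing to prove, so let $j,Y,f$ be as above. By induction the statement holds in the fiber of $X$ over $a_j$, and by conjugation in the fiber over any $y\in Y$. Write $y\approx y'$ if the fibers over $y$ and $y'$ are joined by a horizontal path in $X$. This equivalence relation is invariant under the automorphisms over $Ce$, which are transitive on $Y$. So it suffices to show that one class contains a final segment of $Y$, since that class is then invariant.

Let $(M,g,u)$ be a generic arc in $Y$, and let $u'\in\V$ be such that no point between $u$ and $u'$ (inclusive) has residue in $k_M$. We note that $g(u)\approx g(u')$. Indeed, the fiber over $g(u)$ contains a point $G(u)$ with $G$ an $\Lo$-definable map over $M$. By Lemma~\ref{basic}~i), $(M,G,z)$ is a generic arc in $X$ and $G_j(z)=g(z)$ for all $z$ between $u$ and $u'$. Thus $\tau\mapsto G(u+\tau(u'-u))$ is a horizontal path.

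If $I=\V$, this gives $f(a,t)\approx f(a,t')$ for all large $t,t'$, as required.

Suppose $I=\m$. Let $(r,r',s)\in\m^3$ be large over $D$. It is enough to show $f(a,r)\approx f(a,r')$, since any two large elements can be compared with a third which is large over both. By Lemma~\ref{ends}~ii), choose $x\in X\cap D\gen s^n$ with $f(x,s)=a_j$. As $f(a,r)$ and $f(a,r')$ exceed $a_j$, there are unique $\kappa,\kappa'\in\m^{\ge s}$ with
\[
f(x,\kappa)=f(a,r),\qquad f(x,\kappa')=f(a,r').
\]
Put $N=D\gen r$, so that $k_N=k_D$ and $\kappa\in N\gen s$. Let $1/s^*$ be large in $\V$ over $N$. Then $s^*$ and $s$ have the same $\Lo$-type over $N$; let $\kappa^*\in(0,1)$ be the element of $N\gen{s^*}$ corresponding to $\kappa$. By Lemma~\ref{basic}~iii), $N\gen{s^*}$ and $D\gen{s^*}$ have the same residue field. So there is an $\Lo$-definable $h$ over $D$ with $\kappa^*-h(s^*)\in\m$, and in particular $|\kappa^*-h(s^*)|<(s^*)^2$. This is an $\Lo$-statement over $N$, so $|\kappa-h(s)|<s^2$. As $rs\equiv_Dr's$, also $|\kappa'-h(s)|<s^2$.

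Since $\kappa\ge s$, it follows that $\kappa'/\kappa\in1+\m$. Take the generic arc of Lemma~\ref{ends}~iii) for $x$ and $\kappa$, and let $u'=\kappa'/\lambda\in u+\m$. Then $f(a,r)=g(u)\approx g(u')=f(a,r')$.
\end{proof}

\begin{theorem}\label{tangent}
There is a smallest admissible module. It is bounded, and its $\R$-span has dimension $\dim X$, the maximal rank over $D$ of a point of $X$.
\end{theorem}

\begin{proof}
Order the coordinates so that $a_j\notin\dcl(Cea_{<j})$ for $j\le p$, and $a\in\dcl(Cea_{\le p})$. For a module $\Lambda$ put $\gr_j\Lambda=\{v_j:v\in\Lambda,\ v_{<j}=0\}$. For each $j$ we shall construct an admissible $\Lambda_j$ such that
\begin{equation}\label{graded}
\m\cdot\gr_j\Lambda_j\subseteq\gr_j\Lambda\quad\text{for every admissible }\Lambda .
\end{equation}

Call $x^0\in X$ {\em extreme} over a model $N\supseteq D$ if, for each $j\le p$, the coordinate $x^0_j$ exceeds all the points of $N\gen{x^0_{<j}}$ in the atom $\{x_j:x\in X,\ x_{<j}=x^0_{<j}\}$. Such points exist and realize a single type over $N$. Membership of a formula in this type is expressed by a string of quantifiers ``for all sufficiently large'', so the type is definable over $D$. An extreme point has rank $p$ over $D$, and every $x\in X$ lies in $D\gen{x_{\le p}}$, so $p=\dim X$. Since $a$ and $x^0$ both have rank $n$ over $C$, the tuple $a$ has rank $p$ over $C\gen{x^0}$. Thus $a_{\le p}$ is independent over $C\gen{x^0}$.

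Suppose $(M,g,u)$ is a generic arc in $X$ with $g(u)=a$, that $x^0$ is extreme over $M\gen u$, and that $t$ is large in $\V$ or $\m$ over $M\gen{u,x^0}$. Using end charts over $M$, $M\gen{x^0_1},\dots$ in turn, we see that $M\gen{x^0,t}$ is generated over $M$ by a tuple which is large over $M\gen u$. By Lemma~\ref{basic}~iii),
\begin{equation}\label{stillgeneric}
\res u\notin k_{M\gen{x^0,t}}.
\end{equation}

For $j>p$, write $a_j=h(a_{\le p})$ with $h$ an $\Lo$-definable function over $C\gen{x^0}$. Let $\Lambda_j$ be the set of $v$ such that $v_j=\dd h(a_{\le p})v_{\le p}$ when $x^0$ is extreme over $D\gen v$. This is a $D$-definable module, admissible by \eqref{stillgeneric}, and $\gr_j\Lambda_j=0$.

Now let $j\le p$. We apply Lemma~\ref{ends} and its notation to $e'=(e,a_{<j})$ and the corresponding fiber $X'$ of $X$.

\begin{claim}
If $\Lambda$ is admissible for $e$, and $(M,g,u)$ is a generic arc in $Y$ (relative to $e'$) with $g(u)=a_j$, then $g'(u)\in\gr_j\Lambda$.
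\end{claim}

\begin{claimproof}
Otherwise the set of $x\in X'$ with $x_j=g(u)$ and $g'(u)\notin\gr_j\Lambda(x)$ is nonempty. It is definable over $M\gen u$, so contains a point $G(u)$ with $G$ an $\Lo$-definable map over $M$. But $G'(u)\in\Lambda(G(u))$, and its first $j$ coordinates are $0,\dots,0,g'(u)$.
\end{claimproof}

Let $x^0$ be extreme over $N$, and choose $z\in X'\cap C\gen{x^0,a_{<j}}^n$. We may assume $z_j\le a_j$, as otherwise we argue in the same way with the lower end of $Y$. Let $t$ be large in $I$ over $N\gen{x^0}$. Lemma~\ref{ends}~ii), with $z$ in place of $a$, gives $x^*\in X'\cap C\gen{z,t}^n$ with $f(x^*,t)=z_j$. Then $a_j=f(x^*,\kappa)$ for a unique $\kappa\in I^{\ge t}$. Write $\kappa=h(a_{\le j})$, with $h$ an $\Lo$-definable function over $C\gen{x^0,t}$. All these choices can be made by formulas which do not depend on $N$. As $a_{\le j}$ is independent over $C\gen{x^0,t}$, and $x^*$ is a function of $a_{<j}$ over this model, $h$ is $C^1$ at $a_{\le j}$ and
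\[
\partial_jh(a_{\le j})=1/\partial_tf(x^*,\kappa).
\]
Let $\Lambda_j$ be the set of $v$ such that $\dd h(a_{\le j})v_{\le j}\in I$ when $N$ contains $v$. This is a $D$-definable module. It is admissible by \eqref{stillgeneric} and Lemma~\ref{basic}~ii), because $\kappa\in I$. Let $v\in\Lambda_j$ with $v_{<j}=0$, let $\delta\in\m$, and take $N$ to contain both. Then $v_j\in\V\,\partial_tf(x^*,\kappa)$ and $|\delta|\le\kappa$. By Lemma~\ref{ends}~iii) and the claim,
\[
\delta v_j\in\V\,\kappa\,\partial_tf(x^*,\kappa)\subseteq\gr_j\Lambda .
\]
This proves \eqref{graded}, and also that $\gr_j\Lambda\ne0$ for $j\le p$.

Put $\Lambda^+=\bigcap_j\Lambda_j$, and let $\Lambda\subseteq\Lambda^+$ be admissible. We show by downward induction on $j$ that $\m v\subseteq\Lambda$ for all $v\in\Lambda^+$ with $v_{<j}=0$. Write a given $\delta\in\m$ as $\delta_1\delta_2$ with $\delta_i\in\m$. By \eqref{graded} there is $w\in\Lambda$ such that the first $j$ coordinates of $\delta_1v-w\in\Lambda^+$ vanish. Then $\delta_2(\delta_1v-w)\in\Lambda$ by induction, so $\delta v\in\Lambda$. Hence $\m\Lambda^+\subseteq\Lambda$.

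Any $n+1$ vectors in $\R^n$ satisfy a $\V$-linear relation with a unit coefficient, so $\Lambda^+/\m\Lambda^+$ has dimension at most $n$ over $k$. As admissible modules are closed under finite intersections, there is a smallest one. Its $\R$-span has dimension $p$, by what we have shown about the $\gr_j$. Finally, $X$ is bounded by Lemma~\ref{atoms}. So the coordinates of its points generate a bounded $Ce$-definable $\V$-submodule $B$ of $\R$, and $B^n$ is admissible by Lemma~\ref{basic}~ii).
\end{proof}

\begin{definition}
The smallest admissible module is the {\em tangent module} of $e$ at $a$. We denote it by $\Theta_e(a)$, or $\Theta(a)$.
\end{definition}

\section{Horizontal paths}

We now prove the converse of Proposition~\ref{connected}, that a path which is horizontal for $\Theta$ cannot leave $X$. Throughout, $U$ denotes a $C$-definable set containing $a$, and hence $X$, on which $\Theta(x)$ is a $\V$-module. The first two lemmas replace horizontality by a bound which is uniform along the path. The first is a consequence of definable spherical completeness, which is due to Freni \cite{F}; we give a direct proof of the form we need.

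\begin{lemma}\label{split}
A bounded $M$-definable $\V$-submodule $\Lambda$ of $\R^n$ has the form $B_1\xi_1\oplus\dots\oplus B_p\xi_p$, where the $\xi_j\in M^n$ are linearly independent and the $B_j$ are nonzero bounded $M$-definable $\V$-submodules of $\R$.
\end{lemma}

\begin{proof}
Let $B$ be the image of $\Lambda$ under the first projection. By induction on $n$, the kernel has the form $\Lambda'=\bigoplus B_j\xi_j$. We may assume $B\ne0$. For positive $\beta\in B$, the set $A_\beta$ of $\xi\in\{1\}\times\R^{n-1}$ with $\beta\xi\in\Lambda$ is a coset of $\beta^{-1}\Lambda'$, and it decreases as $\beta$ increases. If these sets have a common point, they have one $\xi\in M^n$, and $\Lambda=B\xi\oplus\Lambda'$. Take affine coordinates along the $\xi_j$, and an end chart for $B$. We are reduced to showing that a definable decreasing chain $(A_t)_{t\in I^{\ge\theta}}$ of cosets of convex subgroups of $\R$ has a common point.

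Suppose the chain has no least member. Then each $A_t$ contains points $l(t)$ and $r(t)$ lying respectively below and above some smaller member, and so $l(t)<r(t')$ for all $t,t'$. Increasing $\theta$, we may take $l$ and $r$ to be $\Lo$-definable. The set of $s$ such that $l(t)<r(t')$ for all $t,t'\in[\theta,s]$ is $\Lo$-definable and contains $I^{\ge\theta}$, so it contains some $s>I$. The supremum of $l$ on $[\theta,s]$ lies between $l(t)$ and $r(t)$ for every $t\in I^{\ge\theta}$, and hence in every $A_t$.
\end{proof}

Apply this to $\Theta(a)$, and choose end charts for the $B_j$. For $U$ small enough and all $x\in U$ we have
\begin{equation}\label{frame}
\Theta(x)=B_1(x)\xi_1(x)\oplus\dots\oplus B_p(x)\xi_p(x),
\end{equation}
where $\beta_j(x,\cdot)$ is a positive end chart for $B_j(x)$ on $I_j^{\ge\theta_j(x)}$, and $\xi_j,\beta_j,\theta_j$ are terms. Put
\[
Q(x,b)=\sum_j[-1,1]\,\beta_j(x,b_j)\,\xi_j(x).
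\]
Let $\gamma$ be a horizontal path in $U$, defined over $M$, and write $\gamma'=\sum u_j\xi_j(\gamma)$. The least $t\ge\theta_j(\gamma(\tau))$ with $\beta_j(\gamma(\tau),t)\ge|u_j(\tau)|$ is an $\Lo$-definable function of $\tau$ with values in $I_j$. By Lemma~\ref{basic}~iv) it is bounded by an element of $I_j\cap M$, as is $\theta_j(\gamma(\tau))$. So if $b\in\prod I_j$ is large over $M$, then
\begin{equation}\label{box}
\gamma'(\tau)\in Q(\gamma(\tau),b)\quad\text{for all but finitely many }\tau .
\end{equation}

\begin{lemma}\label{uniform}
Let $(K(x,t))_{t\in I}$ be a $C$-definable family of convex subsets of $\R^n$, increasing in $t$, with $\Theta(a)\subseteq\bigcup_tK(a,t)$. If $U$ is small enough, then for every horizontal path $\gamma$ in $U$ there is $t\in I$ such that $K(\gamma(\tau),t)$ is nonempty for all $\tau$, and contains $\gamma'(\tau)$ for all but finitely many $\tau$.
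\end{lemma}

\begin{proof}
We use the following observation, in which $a$ may be any tuple.

\begin{claim}
Let $\varphi$ be a formula over $C$ such that $\varphi(a,b)$ holds for $b$ large over $C\gen a$. There is a $C$-definable $U\ni a$ such that, if $S\subseteq U$ is $\Lo$-definable over $M$ and $b$ is large over $M$, then $\varphi(x,b)$ holds for all $x\in S$.
\end{claim}

\begin{claimproof}
If $b\in I_1$ is a single element, there is a term $\theta$ such that $\theta(a)\in I_1$ and $\varphi(a,\cdot)$ holds on $I_1^{\ge\theta(a)}$. Let $U$ be the set of $x$ with the same property. Then $\theta(S)$ is bounded by an element of $I_1\cap M$, which gives the result. In general, apply induction to the tuples $ab_1$ and $b_{>1}$ to obtain a set $U_1$, and then the first case to the formula $(x,b_1)\in U_1$ to obtain $U$. The set $S\times\{b_1\}$ is then contained in $U_1$ and $\Lo$-definable over $M\gen{b_1}$.
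\end{claimproof}

Let $(b,t)\in\prod I_j\times I$ be large over $D$. The box $Q(a,b)$ is the convex hull of finitely many points of $\Theta(a)\cap D\gen b^n$, so $Q(a,b)\subseteq K(a,t)$. Apply the claim to this formula, with $S$ the image of $\gamma$, and use \eqref{box}.
\end{proof}

The next lemma is the main step. Read in an end chart, the motion of a cut along a path is governed by a differential equation in one variable. We show that its solutions cannot escape from $\V$, by comparing them with supersolutions supplied by generic arcs.

\begin{lemma}\label{cut}
Let $f,\theta$ be terms such that $f(a,\cdot)$ is an end chart on $\V^{\ge\theta(a)}$ for a $Ce$-definable initial segment of $\R$. Let $H(x)$ be the initial segment generated by $f(x,\V^{\ge\theta(x)})$. If $U$ is small enough, $H$ is constant along every horizontal path in $U$.
\end{lemma}

\begin{proof}
If $t$ is large over $D$, then $at$ is independent over $C$, so $f$ is $C^1$ near $(a,t)$. Put
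\[
\rho(x,v,t)=-\frac{\dd_xf(x,t)\,v}{\partial_tf(x,t)} .
\]
Let $\Lambda^0$ be the module of $v$ such that $\rho(a,v,t)\in\V$ for all sufficiently large $t\in\V$. For $v\in\Lambda^0$, Lemma~\ref{basic}~iii) shows that $\res\rho(a,v,t)$ is eventually a definable function of $\res t$. We write $\bar\rho_v$ for its germ at $+\infty$.

Call a positive definable germ $w$ at $+\infty$ in $k$ {\em slow} if there is an $\Lo$-definable family of $C^1$ functions $h_t$ on $[0,1]$ such that, for all sufficiently large $t\in\V$,
\[
h_t(0)=t,\qquad h_t(s)\in\V^{\ge t},\qquad h_t'(s)\in\V,\qquad\res h_t'(s)\ge w(\res h_t(s))
\]
for all $s\in[0,1]$. For example, the constant $1$ is slow.

\begin{claim}
If $v$ is a generic velocity of $X$ at $a$, then $v\in\Lambda^0$, and either $\bar\rho_v=0$ or some positive constant multiple of $|\bar\rho_v|$ is slow.
\end{claim}

\begin{claimproof}
Let $(M,g,u)$ be a generic arc with $g(u)=a$ and $g'(u)=v$. Let $f_0=f(x_0,\cdot)$ for some $x_0\in X\cap M^n$; this is an end chart for $H(a)$ over $M$. For $t$ large in $\V$ over $M\gen u$, there is a unique large $G(u,t)$ with
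\[
f(g(u),G(u,t))=f_0(t),
\]
and we may take $G$ to be $\Lo$-definable over $M$. Put $P(z,t)=\rho(g(z),g'(z),t)$. As $ut$ is independent over $M$, we may differentiate to obtain
\[
\partial_uG(u,t)=P(u,G(u,t)).
\]
By Lemma~\ref{basic}~iii) and ii), applied over $M\gen t$, the left side is in $\V$. The pair $(u,G(u,t))$ realizes the type $q=\tp(u,t/M)$. So $P(u,t)\in\V$, and $v\in\Lambda^0$.

Suppose $\bar\rho_v\ne0$. Take $J=[u-\eta,u+\eta]$ as in Lemma~\ref{basic}~i), and let $M'=M\gen{u,\eta}$. If $t$ is large over $M'$, then every pair in $J\times\{t\}$ realizes $q$. Indeed, a function which is $\Lo$-definable over $M$ and maps one point of $J$ into $\V$ maps all of $J$ into $\V$, and so is bounded on $J$ by an element of $\V\cap M'$. The signs of $P$ and $\partial_zP$ are determined by $q$. Hence, on one of the two halves of $J$,
\[
|P(z,t)|\ge|P(u,t)|\quad\text{for all $t$ large over }M' .
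\]
Parametrize this half linearly as $z(s)$, $s\in[0,1]$, so that $z'=\pm\eta$ has the sign of $P$. Given $t$ large over $M'$, there is $t^*$ large over $M'$ with $G(z(0),t^*)=t$, since $f_0$ and $f(g(z(0)),\cdot)$ are end charts over $M'$ for the same set. Let $h_t(s)=G(z(s),t^*)$. Each pair $(z(s),h_t(s))$ realizes $q$, so $h_t'(s)=\eta|P(z(s),h_t(s))|$ is a positive element of $\V$. Thus $h_t(s)\ge t$ is large over $M'$, and $h_t'(s)\ge\eta|P(u,h_t(s))|$. This shows that $\res(\eta)|\bar\rho_v|$ is slow.
\end{claimproof}

The map $v\mapsto\bar\rho_v$ is linear and kills $\m\Lambda^0$, so its image has finite dimension over $k$. Let $\Lambda^1$ be the preimage of the subspace spanned by the images of the generic velocities. It is definable and invariant over $D$, hence admissible. The subspace is spanned by finitely many such images, and germs are linearly ordered. So by the claim there is a slow $w$ such that each $|\bar\rho_v|$ with $v\in\Lambda^1$ is at most a constant multiple of $w$. As $D$ is a model, we may take $w$ and its family $h_t$ to be defined over $D$. By Fact~\ref{residue} we can write $w=w(\res r(a),\cdot)$, where $w(\cdot,\cdot)$ is $\emptyset$-definable in $k$ and $r=(r_1,\dots,r_m)$ is a tuple of terms with $r(a)\in\V^m$. By Theorem~\ref{resolution}, $\res r(a)\in\dcl(Ce)$. So the module $\{v:\dd r(a)v\in\m^m\}$ is admissible, by Lemma~\ref{basic}~ii).

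For $t_0\in\V$, let $K(x,t_0)$ be the set of $v$ such that $\dd r(x)v\in\m^m$ and, for all $t\in\V^{\ge t_0}$,
\[
\rho(x,v,t)\in\V\quad\text{and}\quad|\res\rho(x,v,t)|\le\res(t_0)\,w(\res r(x),\res t).
\]
We take $K(x,t_0)$ to be empty unless $t_0\ge\max(1,\theta(x))$, $r(x)\in\V^m$, $r$ is $C^1$ near $x$, and, for all $t\in\V^{\ge t_0}$, $f$ is $C^1$ near $(x,t)$ and $w(\res r(x),\res t)>0$. These sets are convex and increase with $t_0$. For $x=a$ their union contains $\Theta(a)$, by minimality of the latter. Take $U$ as in Lemma~\ref{uniform}, and so small that, for $x\in U$, the germ $w(\res r(x),\cdot)$ is slow and $\partial_tf(x,\cdot)>0$ on $\V^{\ge\theta(x)}$.

Let $\gamma$ be a horizontal path in $U$, and let $t_0$ be given by Lemma~\ref{uniform}. By the mean value theorem, $\res r(\gamma(\tau))$ is constant. So a single slow germ $w$, with a single family $h_t$, serves along the whole path. Let $\varepsilon=1/(2t_0)$ and let $\tau_0,\tau_1\in[0,1]$ with $|\tau_1-\tau_0|\le\varepsilon$. Put $\tau(s)=\tau_0+s(\tau_1-\tau_0)$. For sufficiently large $t\in\V$, the continuous function $s\mapsto f(\gamma(\tau(s)),h_t(s))$ has derivative
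\[
\partial_tf\cdot\big(h_t'(s)-(\tau_1-\tau_0)\,\rho(\gamma,\gamma',h_t(s))\big)
\]
outside a finite set. The second factor has residue at least $w(\res h_t(s))/2$, so the derivative is positive. Hence $f(\gamma(\tau_0),t)\le f(\gamma(\tau_1),h_t(1))$. It follows that $H(\gamma(\tau_0))\subseteq H(\gamma(\tau_1))$, and by symmetry they are equal.

Thus the definable set $Z=\{\tau:H(\gamma(\tau))=H(\gamma(0))\}$ contains every point of $[0,1]$ within $\varepsilon$ of one of its points. As $\res\varepsilon>0$ and $k$ is o-minimal, $\res(Z)$ is the whole unit interval of $k$, and so $Z=[0,1]$.
\end{proof}

\begin{proposition}\label{sound}
If $U$ is small enough, $F$ is constant along every horizontal path in $U$.
\end{proposition}

\begin{proof}
If $X$ is a point, then $\Theta=0$ and horizontal paths are constant. Otherwise let $j,Y,f,\theta,I$ be as before Lemma~\ref{ends}. By induction the proposition holds for $(e,a_j)$; let $\Theta_1$ be its tangent module and $U_1$ the set obtained.

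Let $H(x)$ be the initial segment generated by $f(x,I^{\ge\theta(x)})$. Take $U$ so small that $f(x,\cdot)$ is an end chart for $H(x)$ for all $x\in U$. By Lemma~\ref{cut} we may assume that $H$ is constant along horizontal paths. (If $I=\m$, apply the lemma to $-(\R\setminus H(a))$, which has the end chart $t\mapsto-f(a,1/t)$ on a final segment of $\V$.)

Choose a term $\sigma$ such that, for all sufficiently large $y\in Y$, the point $\sigma(a,y)$ is in $X$ and has $j$th coordinate $y$. For $t\in I$, let $K(x,t)$ be the set of $v$ such that
\[
\dd_x\sigma(x,y)\,v\in\Theta_1(\sigma(x,y))\quad\text{for all $y\in H(x)$ with }y\ge f(x,t).
\]
We take $K(x,t)$ to be empty unless $t\ge\theta(x)$ and, for all these $y$, $\sigma$ is $C^1$ near $(x,y)$, $\sigma(x,y)\in U_1$ and $F(\sigma(x,y))=F(x)$. These conditions hold for $x=a$ and sufficiently large $t$.

The $D$-definable module $\bigcup_tK(a,t)$ is admissible. For let $(M,g,u)$ be a generic arc in $X$ with $g(u)=a$, and let $y\in Y$ exceed $Y\cap M\gen u$. Then $M\gen y$ is generated over $M$ by an element which is large over $M\gen u$, so $\res u\notin k_{M\gen y}$. Hence $z\mapsto\sigma(g(z),y)$ gives a generic arc, relative to $(e,y)$, in the fiber of $X$ over $y$. Its velocity $\dd_x\sigma(a,y)g'(u)$ therefore lies in $\Theta_1(\sigma(a,y))$.

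Shrink $U$ according to Lemma~\ref{uniform}. Let $\gamma$ be a horizontal path in $U$, and let $t$ be given by that lemma. The points $f(\gamma(\tau),t)$ form an $\Lo$-definable subset of the fixed segment $H(\gamma(0))$, so by Lemma~\ref{basic}~iv) they are bounded by some $y$ in that segment. Then $\tau\mapsto\sigma(\gamma(\tau),y)$ is a path in $U_1$ which is horizontal for $\Theta_1$. So $F(\gamma(\tau))=F(\sigma(\gamma(\tau),y))$ is constant.
\end{proof}

\section{Classification of imaginaries}

\subsection{Elimination of imaginaries}

Putting the last two sections together gives the main theorem.

\begin{theorem}\label{main}
Let $a$ resolve the imaginary $e=F(a)$. There is a $C$-definable set $U$ containing $a$ such that the leaves of $\Theta_e$ in $U$ are exactly the fibers of $F|_U$. The leaf through $a$ is the set of realizations of $\tp(a/Ce)$, and its code is interdefinable with $e$ over $C$.
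\end{theorem}

\begin{proof}
Take $U_0$ as in Proposition~\ref{sound}. Let $\varphi(x,e)$ isolate $\tp(a/Ce)$. We may assume $\varphi(x,F(x))$ holds on $U_0$, so that $X$ is a fiber of $F|_{U_0}$. By Proposition~\ref{connected} and compactness, there is one family of paths, $\Lo$-definable over $C$, which contains a horizontal path in $X$ between any two points of $X$. Let $U$ be the union of those fibers of $F|_{U_0}$ in which any two points are joined by a horizontal path from this family. Then $U$ is $C$-definable and contains $X$. Each fiber of $F|_U$ is contained in a leaf by construction, and each leaf is contained in a fiber by Proposition~\ref{sound}.
\end{proof}

If $T$ is exponential, the modules $B_j(x)$ in \eqref{frame} need not be multiples of $\V$ or $\m$; consider $\bigcup_{t\in\V}[-\omega^t,\omega^t]$ for $\omega>\V$. They can be removed at the cost of additional coordinates.

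\begin{corollary}\label{EI}
Every imaginary is interdefinable over $C$ with an element of a leaf sort, and every set interpretable over $C$ is in $C$-definable bijection with a finite disjoint union of leaf sorts. In particular, for every o-minimal theory of fields $T$, the theory of $(\R,\V,c)$ with $c>\V$ eliminates imaginaries in the leaf sorts.
\end{corollary}

\begin{proof}
Let $a$ resolve $e$, and take $U$ as in Theorem~\ref{main}, starting from a set $U_0$ on which \eqref{frame} holds. As $a$ is independent over $C$, we may assume the $\xi_j$ are $C^1$ near each point of $U$. If $T$ is power-bounded, Fact~\ref{residue} shows that each $B_j(a)$ is $\alpha\V$ or $\alpha\m$ with $\alpha\in D$. Rescaling the $\xi_j$, we may then assume that the leaves in $U$ form a leaf sort.

In general, let $U^*$ be the set of $(x,t)\in U\times\prod I_j$ with $t_j>\theta_j(x)$ for all $j$, and put
\[
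\Lambda^*(x,t)=\bigoplus_j\V\,\beta_j(x,t_j)\xi_j(x)\ \oplus\ \bigoplus_jI_j\,\partial_{t_j}.
\]
Having chosen the $\theta_j$ large enough and $U_0$ small enough, we may assume these vector fields are $C^1$ near each point of $U^*$. A horizontal path in $U^*$ projects to a horizontal path in $U$. Conversely, suppose $(x,t),(x',t')\in U^*$ and that $\gamma$ is a horizontal path in $U$ from $x$ to $x'$. Let $b$ be large over a model defining all of these. Move along a segment from $(x,t)$ to $(x,b)$, then along $(\gamma,b)$, and then along a segment to $(x',t')$. This path is horizontal by \eqref{box}. So the leaves in $U^*$ are the preimages of the leaves in $U$, and they form a leaf sort in $C$-definable bijection with $F(U)$.

The second statement follows by compactness, since a $C$-definable subset of a leaf sort is again a leaf sort. For the last, take $C=\gen c$.
\end{proof}

\subsection{Complete invariants}

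It remains to say when two leaves code the same imaginary.

\begin{theorem}\label{galois}
Suppose $a$ resolves both $e$ and $e'$. Then
\[
e'\in\dcl(Ce)\iff\Theta_e(a)\subseteq\Theta_{e'}(a).
\]
\end{theorem}

\begin{proof}
Write $e'=F'(a)$, and let $X'$ be the set of realizations of $\tp(a/Ce')$. If $e'\in\dcl(Ce)$, then $X\subseteq X'$ and every generic arc in $X$ is one in $X'$. So $\Theta_{e'}(a)$ is admissible for $e$. Conversely, suppose the inclusion holds. By Proposition~\ref{connected}, any two points of $X$ are joined by a path in $X$ which is horizontal for $\Theta_{e'}$. Since $X$ is contained in every $C$-definable set containing $a$, Proposition~\ref{sound} for $e'$ shows that $F'$ is constant on $X$. Thus $e'\in\dcl(Ce)$.
\end{proof}

\begin{corollary}\label{invariants}
Let $a$ resolve $e$ and let $a'$ resolve $e'$. The following are equivalent:
\begin{enumerate}[i)]
\item $e$ is interdefinable over $C$ with a conjugate of $e'$ over $C$;
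\item there is a $C^1$ diffeomorphism $\phi$ between open sets, $\Lo$-definable over $C$ and defined at $a$, with $\phi(a)\equiv_Ca'$ and $\dd\phi(a)\,\Theta_e(a)=\Theta_{e'}(\phi(a))$.
\end{enumerate}
\end{corollary}

\begin{proof}
Two tuples independent over $C$ generate the same model if and only if they correspond under a $C^1$ diffeomorphism between open sets which is $\Lo$-definable over $C$. Such tuples resolve the same imaginaries. The diffeomorphism carries generic arcs to generic arcs, so its differential carries tangent modules to tangent modules.

Assume i). Replacing $a'e'$ by a conjugate, we may assume that $e$ and $e'$ are interdefinable and, by Theorem~\ref{resolution}, that $C\gen a=C\gen{a'}$. This gives ii). Assume ii). After conjugation $a'=\phi(a)$. Then $a$ resolves $e'$ and $\Theta_{e'}(a)=\Theta_e(a)$, so i) follows from Theorem~\ref{galois}.
\end{proof}

\end{document}
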